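\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\tK}{\tilde{\mathcal K}}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title{Entire Ancient Solutions of Flows by Powers of the Gauss Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\K\subset\R^{n+1}$, $n\ge2$, be a convex body whose boundary is
smooth and has positive Gauss curvature $K$. For $\alpha>0$, the
$\alpha$-Gauss curvature flow moves a parametrization $F$ of the
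boundary along the inward unit normal $\mathbf n$ by
\begin{equation}\label{flow}
\partial_tF=K^\alpha\,\mathbf n .
\end{equation}

Chow \cite{chow85} showed that the body shrinks to a point in finite
time. The power $\alpha=1/(n+2)$ gives the affine normal flow, for
which Andrews \cite{andrews96} proved that the limiting shape is an
ellipsoid. For every larger power the limiting shape is a sphere, by
Andrews-Guan-Ni \cite{agn} and Brendle-Choi-Daskalopoulos \cite{bcd}.

By an \emph{ancient oval} we mean a smooth, positively curved solution
$\K_t$, $-\infty<t<0$, which shrinks to the origin at time $0$. It is
\emph{entire} if $\bigcup_t\K_t=\R^{n+1}$. Loftin-Tsui \cite{lt} proved
that the ancient ovals of the affine normal flow are the shrinking
ellipsoids. For $\alpha=1$, Wang-Zhu \cite{wz} have recently shown that
the only entire ancient oval is the shrinking sphere. In this paper we
study entire ovals for
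\begin{equation}\label{range}
\frac1{n+2}<\alpha<\frac12 .
\end{equation}
In this range the ellipsoids are replaced by solutions which are not
self-similar, but which are still parametrized by symmetric matrices.

Put $q=1/\alpha$ and $b=n+2-q\in(0,n)$. For each integer $1\le k<q-1$,
and $m=n+1-k$, we construct in Section \ref{soliton-sec} an
$O(m)\times O(k)$-invariant convex body $\Sigma\subset\R^m\times\R^k$
and two exponents $0<\beta_1<1/(1+n\alpha)<\beta_2$. Let $B$ be a
positive semidefinite matrix of rank $k$ on $\R^{n+1}$. Identify its
kernel with $\R^m$ and its image with $\R^k$, let $\det B$ be the
product of its nonzero eigenvalues, and set
$$\Sigma^B_t=\diag\left((\det B)^{-\frac2{2m-b}}\,|t|^{\beta_1}I_m,\
|t|^{\beta_2}B\right)\Sigma .$$

\begin{thm}\label{exist-unique}
Assume (\ref{range}). For each positive semidefinite $B$ with
$1\le\operatorname{rank}B<1/\alpha-1$, there is exactly one ancient
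oval $\K^B$ such that
$$(1-o(1))\,\Sigma^B_t\subset\K^B_t\subset(1+o(1))\,\Sigma^B_t
\qquad\mbox{as }t\to-\infty .$$
It is entire, and it is invariant under every orthogonal map which
commutes with $B$.
\end{thm}

The uniqueness here assumes no symmetry. Call an oval
\emph{unconditional} if it is symmetric in $n+1$ mutually orthogonal
hyperplanes, as each $\K^B$ is. Let $\K^0$ be the shrinking sphere. Our
main result is that the list is complete among unconditional ovals,
with no hypothesis of pinching, noncollapsing or asymptotic behavior.

\begin{thm}\label{classify}
Assume (\ref{range}), and that $1/\alpha$ is not an integer. Then
$B\mapsto\K^B$ is a bijection from the positive semidefinite matrices
of rank less than $1/\alpha-1$ onto the entire unconditional ancient
ovals. If $\alpha<1/(n+1)$, every unconditional ancient oval is entire.
\end{thm}

Up to rotation and parabolic dilation, rank $k$ contributes a family
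with $k-1$ parameters, and a new family appears each time $1/\alpha$
passes an integer. In $\R^3$, for example, we find the sphere and one
elongated surface of revolution when $1/3<\alpha<1/2$. When
$1/4<\alpha<1/3$ there is also a one-parameter family of flattened
ovals.

The proofs rely on what remains of affine invariance. A linear image of
a solution of (\ref{flow}) solves the same parabolic Monge-Amp\`ere
equation with a different weight. If we normalize an ancient oval by
linear maps and let $t\to-\infty$, the weight becomes singular along a
subspace, and $\Sigma^B_t$ is a soliton of this limit equation. Its
exponents are selected by a saddle connection of an ODE, not by
scaling, and we have no entropy which detects it. We use maximum
principles instead. One of them, for a ratio of two shear Jacobi
fields, shows that each blow-down is $O(m)\times O(k)$-symmetric. The
blow-down is then described by a scalar invariant whose stationary
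profiles foliate a square, and sliding these profiles identifies it
with the soliton.

The other main ingredient is a spectral gap: the Jacobi fields of the
soliton which do not decay all come from symmetries of the limit
equation. An iteration over scales then gives existence, uniqueness,
and the convergence of the normalizing maps. The local estimates come
from the Pogorelov-type bound of Guti\'errez-Huang \cite{gh}, in the
form given by Loftin-Tsui \cite{lt}. Near the singular subspace a single
explicit barrier takes their place.

Most earlier work on ancient ovals above the affine power concerns
$\alpha>1/2$. Curves were treated by Daskalopoulos-Hamilton-\v Se\v sum
\cite{dhs} and by Bourni et al.\ \cite{bcnsww}. Solutions confined to
cylinders and slabs were studied by Choi-Choi-Daskalopoulos \cite{ccd}
and Choi-Choi-Noh \cite{ccn}, and were classified for $\alpha=1$ in
\cite{wz}, where swept volumes are used much as in our Section
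\ref{speed-sec}. In the range (\ref{range}), the closest result we know
is that of Risa-Sinestrari \cite{rs}: an ancient oval with uniformly
pinched principal curvatures is a sphere.

Our theorems may be compared with the description of ancient ovals for
mean curvature flow \cite{ads,dh,cdz}. There the blow-down is a
cylinder, while here it is compact. The idea of using symmetries to
remove the modes which do not decay appears in \cite{ads}. The
contraction in Lemma \ref{symmetry} is modeled on the proof of Harris's
ergodic theorem by Hairer-Mattingly \cite{hm}.

We expect Theorem \ref{classify} to hold without the reflection
symmetry, but we do not prove this. The symmetry is used in Sections
\ref{speed-sec} and \ref{blow-sec} to identify the blow-downs. We also
leave open the classification when $1/\alpha$ is an integer, and that
of the ovals which are not entire.

In Section \ref{support-sec} we set up the weighted equation and its
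interior estimates, and Section \ref{barrier-sec} contains the barrier.
The solitons are constructed in Section \ref{soliton-sec}. Section
\ref{speed-sec} bounds the speed of an entire unconditional oval, and
Section \ref{blow-sec} classifies its blow-downs. Sections
\ref{linear-sec} and \ref{stab-sec} treat the stability of the
solitons. The theorems are proved in Section \ref{final-sec}.

Notation: We assume (\ref{range}) throughout. We write
$x=(x',x'')\in\R^m\times\R^k$, where $m+k=n+1$ and $m>b$; equivalently,
$0\le k<q-1$. Bounds on homogeneous functions refer to their
restrictions to $\sph^n$. The positive constants $c,C$ may change from
line to line, and $f\approx g$ means $cg\le f\le Cg$.

\section{The support function}\label{support-sec}

Let $h(x,t)=\max_{X\in\K_t}x\cdot X$ and $\psi=-\partial_th$. Define
$S(h)$ by $\cof D^2h=S(h)\,x\otimes x$. It is homogeneous of degree
$-n-2$, and on $\sph^n$ it is $1/K$, the density of the surface area
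measure. We say that $\K_t$ is a flow with \emph{weight} $w$ if
\begin{equation}\label{weighted}
\psi^q\,S(h)=w .
\end{equation}
Equation (\ref{flow}) is the case $w=|x|^{-b}$. If $\K_t$ has weight
$w$, $A$ is an invertible matrix and $T>0$, then
\begin{equation}\label{transform}
A\K_{Tt}\quad\mbox{has weight}\quad T^q(\det A)^2\,w(A^\top x).
\end{equation}

A \emph{smooth flow} is a smooth, positively curved flow with weight
$|Mx|^{-b}$, $M$ invertible. By (\ref{transform}), two facts about
(\ref{flow}) apply to it. It exists until it shrinks to a point
\cite{chow85}. If it starts at time $t_0$, then
$(t-t_0)^{n\alpha/(1+n\alpha)}\psi$ is nondecreasing in $t$; this is the
Harnack inequality \cite{chow91,andrews94}.

We often use the following consequence. Suppose smooth flows converge
uniformly on a time interval to a family with
$\Lambda^{-1}\le-\partial_th\le\Lambda$. Comparing $\psi$ with
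difference quotients, we see that on compact subsets of the open
interval they eventually satisfy $(2\Lambda)^{-1}\le\psi\le2\Lambda$,
and that $\psi$ has uniformly bounded variation in $t$.

The linearization of (\ref{weighted}) is
$\LL f=\partial_tf-\alpha\psi h^{ij}f_{ij}$, where $f$ is homogeneous
of degree one and $h^{ij}$ is the inverse of $D^2h$ on $x^\perp$. Since
$\LL\psi=0$, the operator $\Box\varphi=\psi^{-1}\LL(\psi\varphi)$ is
parabolic on $\sph^n$ with no term of order zero. Differentiating
(\ref{transform}) in $A$ gives
\begin{equation}\label{jacobi}
\Box\left(\frac{x_jh_i}\psi\right)
=-\alpha\left(2\delta_{ij}+x_j\,\partial_i\log w\right).
\end{equation}

For a $k\times k$ matrix $E$, put $w_E=(|x'|^2+|Ex''|^2)^{-b/2}$. The
limit equation has the singular weight $w_0=|x'|^{-b}$, which is
integrable on $\sph^n$ because $m>b$. Let
$$\G=\left\{\diag(\lambda I_m,B):\ \lambda>0,\
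\lambda^{2m-b}(\det B)^2=1\right\}.$$
A \emph{symmetry} is a map $\K_t\mapsto A(\K_{t+\tau}+X)$ with
$A\in\G$. It changes $w_E$ to $w_{EB^\top/\lambda}$, and so it
preserves $w_0$.

\begin{lem}\label{interior}
Consider a smooth flow on $[t_1,t_2]$ with
$\Lambda^{-1}\le h,\psi\le\Lambda$ and
$\Lambda^{-1}|x'|\le|Mx|\le\Lambda|x|$. On
$\{|x'|\ge\varepsilon\}\times[t_1+\varepsilon,t_2]$, all derivatives of
$h$ are bounded and $D^2h\ge c$ on $x^\perp$, with constants depending
only on $n,\alpha,\Lambda,\varepsilon$ and the order of the derivative.
\end{lem}

\begin{proof}
It suffices to prove the estimates along a subsequence of any sequence
of such flows. The support functions are uniformly Lipschitz, so we may
assume they converge. The limit satisfies $c\le S(h)\le C|x'|^{-b}$ as
measures.

Where a convex function has Monge-Amp\`ere density between two positive
constants, a contact set with a supporting plane has no extreme point
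unless it is a single point \cite{caf}. So if a normal cone of the
limit body is not a ray, all its extreme rays lie in $\{x'=0\}$, and
then the whole cone does. Thus in affine charts the limit is strictly
convex away from $\{x'=0\}$.

Let $\ell$ support the limit at such a point at time $t_0$. Since
$\psi\ge\Lambda^{-1}$, the bowl-shaped domains
$\{h<\ell+\delta,\ t\le t_0\}$ have small diameter for small $\delta$
and all late terms of the sequence. In the chart the equation is
$\partial_th=-w^\alpha(\det D^2h)^{-\alpha}$. On such a domain,
\cite[Proposition 11.1]{lt} bounds $(\ell+\delta-h)|D^2h|$ in terms of
$w$ and the $C^1$ norm of $h-\ell$. As $\det D^2h\ge c$, the equation
is uniformly parabolic. It is concave, so Krylov's estimates
\cite{krylov} and Schauder theory finish the proof.
\end{proof}

\section{A barrier}\label{barrier-sec}

Fix $\kappa\in(0,1)$ with $b+n\kappa<m$, and define $\gamma\in(1,2)$ by
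$m(2-\gamma)=b+n\kappa$. Our barrier is
$$g(x)=\|x\|_{\ell^1}+\|x\|_{\ell^\gamma}.$$
It has a convex corner along each coordinate hyperplane. Off these
hyperplanes, $S(g)\approx\prod_i|x_i|^{\gamma-2}$. Therefore
\begin{equation}\label{Sg}
\left(|x'|^bS(g)\right)^{1/n}\ge c|x'|^{-\kappa},\qquad
|x'|^bS(g)\to\infty\ \mbox{ as }\ \min_i|x_i|\to0 .
\end{equation}

We compare bodies and weights by
$$\dist(\K,\tK)=\max_{\sph^n}|\tilde h/h-1|,\qquad
\|w-\tilde w\|_*=\sup_{\sph^n}|x'|^{\frac bn+\kappa}
\left|w^{\frac1n}-\tilde w^{\frac1n}\right| .$$
The first quantity is invariant under linear maps. Put
$[E]=|E|^{1+\kappa}|E^{-1}|$. Since
$\min(1,|E|^2/|x'|^2)\le|E|^\kappa|x'|^{-\kappa}$, we have, for
$|B-I|\le1/2$,
\begin{equation}\label{weight-est}
\|w_E-w_0\|_*\le C|E|^\kappa,\qquad
\|w_{EB}-w_E\|_*\le C|B-I|\,[E].
\end{equation}

\begin{lem}\label{compare}
Let $h,\tilde h$ be flows on $[-2,-1]$ which are $C^1$ in $x$, and
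smooth off the coordinate hyperplanes. Assume
$\Lambda^{-1}\le h,\psi\le\Lambda$ and $w\le\Lambda|x'|^{-b}$. Put
$N(t)=\dist(\K_t,\tK_t)$ and $\sigma=\|w-\tilde w\|_*$. There are
$\varepsilon_0,C$, depending only on $n,\alpha,\Lambda$, such that if
$N(-2)+\sigma$ is small enough, then
\begin{align}
N(t)&\le C(N(-2)+\sigma),\label{growth}\\
N(-1)&\le\tfrac14N(-2)+C(\sigma+N^\circ),\label{no-conc}
\end{align}
where $N^\circ$ is the maximum of $|\tilde h/h-1|$ on
$\{|x'|\ge\varepsilon_0\}\times[-2,-1]$.
\end{lem}

\begin{proof}
We may increase $\sigma$ slightly and assume it positive. For a small
$\delta>0$ and a small function $\chi(t)$, consider a first point where
$|\tilde h-h|+\delta g<\chi h$ fails. Because of the corners of $g$, it
is not on a coordinate hyperplane. Put $\eta=\chi-\chi'h/\psi$.
Comparing derivatives and using the concavity of $\det^{1/n}$, we find
one of
\begin{align*}
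\tilde\psi&\le(1+\eta)\psi,&
S(\tilde h)^{1/n}+\delta S(g)^{1/n}&\le(1+\chi)S(h)^{1/n},\\
\tilde\psi&\ge(1-\eta)\psi,&
(1-\chi)S(h)^{1/n}+\delta S(g)^{1/n}&\le S(\tilde h)^{1/n}.
\end{align*}
Insert (\ref{weighted}) and (\ref{Sg}). If $\delta\ge C_1\sigma$ with
$C_1$ large, the difference of the weights is absorbed, and in both
cases
\begin{equation}\label{touch}
\delta|x'|^{-\kappa}\le C\left(\chi+\tfrac qn\eta+C\eta^2\right)_+ .
\end{equation}

Fix $C_2>\max g/h$. For (\ref{growth}), take $\delta=C_1\sigma$ and
$\chi=(N(-2)+C_2\delta)e^{C_3(t+2)}$. If $C_3$ is large, the right side
of (\ref{touch}) vanishes, which is a contradiction. For
(\ref{no-conc}), take
$$\delta=C_1\sigma+\frac{N(-2)+N^\circ}{4C_2},\qquad
\chi=N^\circ+C_2\delta-(1+t)N(-2).$$
Then $\chi+|\eta|\le C\delta$, so (\ref{touch}) forces
$|x'|\ge\varepsilon_0$ for a suitable $\varepsilon_0$. At such points
the inequality cannot fail, by the definition of $N^\circ$.
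\end{proof}

By (\ref{growth}), a smooth flow $\tK$ which starts close to $\K$
exists on the whole interval.

\section{Soliton solutions}\label{soliton-sec}

Let $k\ge1$, and consider an $O(m)\times O(k)$-invariant flow with
weight $w_0$. Put $\rho_1=|x'|$, $\rho_2=|x''|$ and
$X_i=\partial h/\partial\rho_i$. Assume the profile curve $(X_1,X_2)$ is
smooth and positively curved in the open quadrant. Define
$$p=\frac{\rho_1X_1}h,\qquad v=\log\frac p{1-p},\qquad z=\frac\psi h,
\qquad\omega=\partial_v\log\frac{X_1}{X_2}.$$
Here $v=\log(\rho_1/\rho_2)+\log(X_1/X_2)$ is a coordinate on the
curve, and $0<\omega<1$. From $\rho_1dX_1+\rho_2dX_2=0$ we get
\begin{equation}\label{curve}
\partial_v\log X_1=(1-p)\omega,\quad\partial_v\log X_2=-p\omega,\quad
\partial_v\log\frac{\rho_1}{\rho_2}=1-\omega .
\end{equation}

On $\sph^n$ the principal radii are $X_1/\rho_1$, with multiplicity
$m-1$, then $X_2/\rho_2$, with multiplicity $k-1$, and the radius
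$\omega X_1X_2/((1-\omega)h\rho_1\rho_2)$ of the curve. Hence
\begin{equation}\label{radial-S}
S(h)=\frac1h\left(\frac{X_1}{\rho_1}\right)^m
\left(\frac{X_2}{\rho_2}\right)^k\frac\omega{1-\omega},
\end{equation}
and (\ref{weighted}) becomes
\begin{equation}\label{radial-eq}
z^q=\frac{p^{m-b}(1-p)^k}{X_1^{2m-b}X_2^{2k}}\cdot\frac{1-\omega}\omega .
\end{equation}
Thus $\zeta=z_v/z$ depends only on $p$, $\omega$ and $\omega_v$:
$$q\zeta=H(p,\omega)-\frac{\omega_v}{\omega(1-\omega)},\qquad
H=(1-p)\big(m-b-(2m-b)\omega\big)+kp(2\omega-1).$$

The function $\Phi(p,t)=p\log X_1+(1-p)\log X_2$ satisfies
$\Phi_t=-z$ and $\omega=p(1-p)\Phi_{pp}$. So at fixed $p$,
\begin{equation}\label{omega-eq}
\partial_t\omega=-p(1-p)z_{pp}
=-\frac z{p(1-p)}\left(\zeta_v+\zeta^2-(1-2p)\zeta\right).
\end{equation}
Apart from the positive factor $z$, the right side is a local elliptic
operator in $\omega$. It vanishes when $z$ is proportional to
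$1+(s-1)p$ for a constant $s>0$, that is, when
\begin{equation}\label{ode}
p_v=p(1-p),\qquad
\omega_v=\omega(1-\omega)\left(H+q\,\frac{(1-s)p(1-p)}{1+(s-1)p}\right).
\end{equation}
This system has saddles at $(0,\omega_0)$ and $(1,\frac12)$, where
$\omega_0=\frac{m-b}{2m-b}<\frac12$.

\begin{lem}\label{connection}
For exactly one $s>0$, an orbit $\omega_*$ of (\ref{ode}) joins the two
saddles, and this $s$ is less than $1$. The orbits above $\omega_*$
tend to $1$ as $v\to\pm\infty$, and those below tend to $0$.
\end{lem}

\begin{proof}
Let $\omega_-^s$ be the orbit leaving $(0,\omega_0)$ and $\omega_+^s$
the orbit entering $(1,\frac12)$. We have $H<0$ for
$\omega_0\le\omega\le\frac12$ and $0<p<1$. So
$\omega^1_-<\frac12<\omega^1_+$.

For $s=0$ the last factor in (\ref{ode}) is $H+qp$, which has a
positive lower bound near $p=1$ because $q>k$. Thus $\omega_-^0\to1$.
For $p_1$ near $1$, the region $\{p\ge p_1,\ \omega\ge\frac34\}$ is
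forward invariant for all $s\le1$, and $\omega^s_-$ enters it when $s$
is small. Then $\omega^s_->\omega^s_+$. By continuity the two orbits
coincide for some $s\in(0,1)$.

If $s<s'$ both gave connections, their difference $u$ would satisfy
$u_v=a(v)u+f(v)$ with $f>0$ and $a(-\infty)<0<a(+\infty)$. Boundedness
at $-\infty$ would give $u>0$, and boundedness at $+\infty$ would give
$u<0$. The last assertion holds because the only other equilibria are
the corners of the square.
\end{proof}

Define $\beta_1<\beta_2$ by
\begin{equation}\label{exponents}
\beta_1=s\beta_2,\qquad(2m-b)\beta_1+2k\beta_2=q .
\end{equation}
Since $2m-b+2k=n+q$, they lie on opposite sides of $1/(1+n\alpha)$.
Integrating (\ref{curve}) with $\omega=\omega_*$ gives a strictly
convex curve which meets both axes orthogonally. It generates a body
$\Sigma$ with $C^1$ support function. Choose the two constants of
integration so that $\max X_1=1$ and (\ref{radial-eq}) holds with
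$z=\beta_1p+\beta_2(1-p)$. Put
$$R_T=\diag(T^{\beta_1}I_m,T^{\beta_2}I_k),\qquad\Sigma_t=R_{|t|}\Sigma .$$
By (\ref{exponents}), $\Sigma_t$ is a flow with weight $w_0$, and
$\beta_1\le|t|\psi/h\le\beta_2$. By Lemma \ref{compare} it is a limit
of smooth flows. So by Lemma \ref{interior} it is smooth and positively
curved wherever $x'\ne0$.

To view a flow \emph{at scale $T$} means to replace it by
$R_T^{-1}\K_{Tt}$. This fixes $\Sigma_t$, and changes $E$ to
$T^{\beta_1-\beta_2}E$.

\section{The speed estimate}\label{speed-sec}

In this section and the next, $b$ is not an integer, and $\K$ is an
ancient oval symmetric in the coordinate hyperplanes. We assume that
$\K$ is entire or that $b<1$. Let $r_i(t)=h(e_i,t)$, and let
$r_{(1)}\le\dots\le r_{(n+1)}$ be these numbers in increasing order.

By the Harnack inequality $\psi$ is nondecreasing in $t$. Since $h$
vanishes at $t=0$, we get $\psi\le h/|t|$ and $\K_{2t}\subset2\K_t$.
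The \emph{normalization at $t_0$} is the flow
$\diag(r_i(t_0))^{-1}\K_{|t_0|t}$. At time $-1$ it lies between the
unit cross-polytope and the unit cube. Its weight is
$$\hat w=\Gamma\left(\sum\varepsilon_i^2x_i^2\right)^{-b/2},\qquad
\varepsilon_i=\frac{r_{(1)}(t_0)}{r_i(t_0)},$$
for some $\Gamma=\Gamma(t_0)>0$.

\begin{pro}\label{speed}
Let $j<b<j+1$ with $j$ an integer. Then for all $t<0$,
$$r_{(j+1)}\le Cr_{(1)},\qquad\Gamma\approx1,\qquad
c\,\frac h{|t|}\le\psi\le\frac h{|t|}.$$
In particular $\K$ is entire.
\end{pro}

\begin{proof}
Work in a normalization. Surface areas are bounded for $t\ge-1$, and
$\psi S=\hat w^\alpha S^{1-\alpha}$. By H\"older's inequality, the
volume swept out by the points with normal in $V\subset\sph^n$ is
\begin{equation}\label{swept}
\int_{-1}^0\int_V\psi S\le C\left(\int_V\hat w\right)^\alpha .
\end{equation}
Taking $V=\sph^n$ gives $\int\hat w\ge c$. At $t=-1$ we also have
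$\int\hat w=\int\psi^qS\le C$, and
\begin{equation}\label{psi-upper}
\psi(x,-1)\le2\left(h(x,-1)-h(x,-\tfrac12)\right).
\end{equation}

\emph{Step 1.} Let $I$ be a set of $j+1$ indices, and let $\delta$ be
the maximum of $h(\cdot,-1)-h(\cdot,-\frac12)$ on $\sph^n\cap\R^I$. We
claim $\delta\ge c$, and may assume $\delta\le1$. By (\ref{psi-upper}),
$\psi(\cdot,-1)\le C\delta$ on the box
$$\{|x_i|\le1\mbox{ for }i\in I,\quad|x_i|\le\delta\mbox{ for }i\notin I\}.$$
Since $\hat w$ decreases in each $|x_i|$, its integral over the box is
at least $c\delta^{n-j}$. By monotonicity and homogeneity, the part
where $\max_I|x_i|\le\frac12$ carries at most the fraction
$2^{b-j-1}<1$ of this integral. Hence
$$C\ge\int_{|x|\ge1/2}S\,dx\ge c\,\delta^{n-j-q}.$$
The exponent is negative, and the claim follows. So the projection of
$\K_t$ to $\R^I$ loses a fixed fraction of its volume between $t$ and
$t/2$. Therefore $\bar r=(r_{(1)}\cdots r_{(j+1)})^{1/(j+1)}$ satisfies
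\begin{equation}\label{decay}
\bar r(2^{-N}t)\le C\theta^N\bar r(t)\qquad\mbox{for a fixed }\theta<1 .
\end{equation}

\emph{Step 2.} We show that $\vartheta=r_{(1)}/\bar r\ge c$. This is
trivial if $j=0$, so let $j\ge1$ and
$\varepsilon=r_{(1)}/r_{(j+1)}\le\vartheta$. Integrate $\hat w$ over the
part of the cube where the $j$ coordinates of smallest width are at
most $\varepsilon$ in absolute value. This gives
$\Gamma\le C\varepsilon^{b-j}$.

Suppose $\varepsilon_i\ge\frac12$, and put
$\delta=1-h(e_i,-\frac12)\le\frac12$. The tip $\{X_i>1-c\delta\}$ of the
cross-polytope is swept out before time $-\frac12$, while the body
contains a fixed ball. If $c$ is small, the normals involved satisfy
$x_i\ge c'$, and there $\hat w\le C\Gamma$. By (\ref{swept}),
$\delta^{n+1}\le C\Gamma^\alpha$. Apply this at $t_0=2t$ to the index of
smallest width at time $t$. Since $\vartheta(2t)\le2\vartheta(t)$, we
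obtain
$$r_{(1)}(2t)\le\left(1+C\vartheta(t)^c\right)r_{(1)}(t).$$

If $r_{(1)}(2^lt)\le2r_{(1)}(t)$ for $l<N$, then (\ref{decay}) gives
$\vartheta(2^lt)\le C\theta^l\vartheta(t)$ for these $l$. Hence
$r_{(1)}(2^Nt)\le\exp(C\vartheta(t)^c)\,r_{(1)}(t)$. So if
$\vartheta(t)$ were small at one time, $r_{(1)}$ would be bounded by
induction, and $\K$ would not be entire.

Thus $r_{(j+1)}\le Cr_{(1)}$, and (\ref{decay}) holds for $r_{(1)}$.
Since $j+1>b$, we also get $\Gamma\approx\int\hat w\approx1$.

\emph{Step 3.} For any $i$, put
$\rho=1-h(e_i,-\frac12)+\varepsilon_i$. On the spherical cap of radius
$\rho$ about $e_i$ we have $\psi(\cdot,-1)\le C\rho$ and
$\hat w\ge c\rho^{-b}$. So $C\ge\int S\ge c\rho^{n-b-q}=c\rho^{-2}$.
Consequently, at each time,
$$r_i(t/2)\le(1-c)\,r_i(t)\qquad\mbox{or}\qquad r_i(t)\le Cr_{(1)}(t).$$
Consider the last of the times $t,t/2,\dots,2^{-N}t$, if any, at which
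the second alternative holds. It follows that (\ref{decay}) holds for
every $r_i$, with a new $\theta<1$. Hence $2\K_t\subset\K_{Tt}$ for a
fixed $T$, and the monotonicity of $\psi$ gives $\psi\ge h/(T|t|)$.
\end{proof}

\section{Blow-downs}\label{blow-sec}

Let $m$ be the largest index such that $r_{(m)}/r_{(1)}$ is bounded for
$t\le-1$. By Proposition \ref{speed}, $m>b$.

Suppose $m\le n$. Take any sequence of times $t_0\to-\infty$ along
which $r_{(m+1)}/r_{(1)}\to\infty$. After passing to a subsequence and
permuting coordinates, the $m$ smallest widths are $r_1,\dots,r_m$. In
the normalization, replace them by one comparable number, chosen so
that the weight is exactly of the form $w_E$. Then $E\to0$, and a
subsequence converges for all $t<0$. We call the limit a
\emph{blow-down}. It has weight $w_0$. When normalized at any time, it
satisfies the estimates of Proposition \ref{speed} and Lemma
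\ref{interior}, and $r_1\approx\dots\approx r_m$, with uniform
constants.

\begin{lem}\label{symmetry}
On a blow-down, $x_jh_i=x_ih_j$ for $i,j\le m$, and the ratio
$x_jh_i/(x_ih_j)$ is constant in space and time for $i,j>m$. If
$m=n+1$, then $\K$ is the shrinking sphere.
\end{lem}

\begin{proof}
Fix distinct $i,j$, both at most $m$ or both greater than $m$. Fix
$t_*<0$ and $N$, and put $t_l=2^{N-l}t_*$ for $0\le l\le N$. Replace the
flows converging to the blow-down by the smooth flows with the same
values at time $4t_0$ and with weights $w_{\varepsilon I}$,
$\varepsilon\to0$. By Lemma \ref{compare} they have the same limit. We
work with these flows, and $o(1)$ refers to $\varepsilon\to0$ with $N$
fixed. All other constants are independent of $l$ and $N$. If $m=n+1$,
we work with $\K$ itself and take $t_*\le-1$.

On $\Omega=\{x\in\sph^n:x_i,x_j>0\}$ consider
$$P=\frac{x_ih_j}\psi,\qquad Q=\frac{x_jh_i}\psi,\qquad
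\varrho_l=|t_l|\,\frac{r_j(t_l)}{r_i(t_l)} .$$
Both $P$ and $Q$ are positive, vanish on $\partial\Omega$, and are even
in the other variables. By (\ref{jacobi}), $\Box P=\Box Q\ge0$. Also
$\varrho_l\le4\varrho_{l+1}$. Let $G_\eta$ be the part of $\Omega$ where
all coordinates, normalized at $t_l$, have absolute value at least
$\eta$. On $[t_l,t_{l+1}]$ we have $P\le C\varrho_l$ in $\Omega$, and
$P\ge c_\eta\varrho_l$ in $G_\eta$ by Lemma \ref{interior}.

\emph{Step 1.} Let $t'$ be the midpoint of $[t_l,t_{l+1}]$. For each
$\theta>0$ there is $\eta>0$ with the following property. If on
$[t',t_{l+1}]$ we have $\Box\varphi\le0$ and $\varphi\le1$ in $\Omega$,
and $\varphi\le0$ on $\partial\Omega\cup G_\eta$, then
$\varphi(\cdot,t_{l+1})\le\theta$.

Indeed, normalize so that the interval is $[-\frac34,-\frac12]$. We have
\begin{equation}\label{box-g}
\Box(g/\psi)=-\alpha h^{ab}g_{ab}\le-\alpha n\,(S(g)/S(h))^{1/n}.
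\end{equation}
By (\ref{Sg}), $\varphi+c\theta g/\psi+4t+2$ is a strict subsolution
outside $G_\eta$ when $\eta$ is small. It has no maximum on a
coordinate hyperplane inside $\Omega$, and it is at most $\theta$ on
the parabolic boundary.

Let $\mathcal T$ be the solution operator of $\Box\varphi=0$ in
$\Omega$, with zero boundary values, from time $t_l$. Put
$P'=\mathcal TP\le P$. Applying the property to
$\mathcal T1-C_0P/\varrho_l$, with $C_0$ large, gives
\begin{equation}\label{lyapunov}
\mathcal T1\le\tfrac1{16}+C_0P/\varrho_l\qquad\mbox{at }t_{l+1}.
\end{equation}

Fix a small ball in the open positive orthant of the normalized sphere.
Let $u\ge0$ be a supersolution, even in the other variables. Suppose
that $u(\cdot,t_l)\ge\varrho_l$ on half of the ball, or that
$|t|\Box u\ge\varrho_l$ on the ball. The weak Harnack inequality gives
$u\ge c_\eta\varrho_l$ on $G_\eta\times[t',t_{l+1}]$. Now apply the
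property to $P'/(C\varrho_l)-u/(c_\eta\varrho_l)$. For each $\theta>0$
we find $c_\theta>0$ with
\begin{equation}\label{minor}
u\ge c_\theta\,(P'-\theta\varrho_l)\qquad\mbox{at }t_{l+1}.
\end{equation}
From now on $\theta=1/(64C_0)$.

\emph{Step 2.} Let $i,j>m$. Then
$0\le\Box P\le C\varepsilon^\kappa|x'|^{-\kappa}$. By (\ref{box-g}) and
(\ref{Sg}), $P-\mathcal TP$ and $Q-\mathcal TQ$ are $o(1)$. Suppose that
at time $t_l$,
$$\mu^-P-\delta\varrho_l\le Q\le\mu^+P+\delta\varrho_l,\qquad
\mu=\mu^+-\mu^-\ge0,\quad\delta\ge0 .$$
In one of the two inequalities, the gap is at least $c\mu\varrho_l$ on
half of the ball. Apply $\mathcal T$, (\ref{lyapunov}) and
(\ref{minor}). At time $t_{l+1}$ we get inequalities of the same form,
in which $\mu^+$ has increased by at most $C_0\delta$, and
\begin{equation}\label{recursion}
\mu_{\rm new}=(1-c)\mu+2C_0\delta,\qquad
\delta_{\rm new}=\tfrac14\delta+4c\theta\mu+o(1).
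\end{equation}
So at each step $\mu+8C_0\delta$ is multiplied by at most $1-c/2$, up
to $o(1)$.

Put $\vartheta_l=(r_i/r_j)^2(t_l)$, so that $Q\approx\vartheta_l\varrho_l$
on the ball. Start with $\mu^\pm=0$ and $\delta=C\vartheta_0$. Then
$\mu^+$ and $\delta$ stay below $C\vartheta_0$, and hence
$\vartheta_N\le C\vartheta_0$. Interchanging $i$ and $j$ gives
$\vartheta_0\le C\vartheta_N$. Therefore, at time $t_*$,
$$|Q-\mu^+P|\le C(1-c/2)^N\vartheta_N\varrho_N+o(1).$$
The product $\vartheta_N\varrho_N$ does not depend on $N$ in the limit.
Let $\varepsilon\to0$ and then $N\to\infty$. On the blow-down, $Q/P$ is
thus constant in space. It is constant in time because $\Box P=\Box Q=0$.

\emph{Step 3.} Let $i,j\le m$. Now $\varrho_l\approx|t_l|$, and
$\Box P\ge c$ on the ball. Applying (\ref{minor}) to $P-P'$ gives
$P'\le(1-c)P+c\theta\varrho_l$ at $t_{l+1}$. Since $\Box(Q-P)=0$, a bound
$|Q-P|\le\mu P+\delta\varrho_l$ at $t_l$ passes to $t_{l+1}$ with the
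constants (\ref{recursion}). Start with $\mu=0$ and $\delta=C$. In the
limit we get $Q=P$. If $m=n+1$, this says that $\K_t$ is a ball.
\end{proof}

\begin{pro}\label{liouville}
Every blow-down equals $A\Sigma_t$ for a diagonal $A\in\G$.
\end{pro}

\begin{proof}
By Lemma \ref{symmetry}, a diagonal element of $\G$ makes the blow-down
$O(m)\times O(k)$-invariant. We use the notation of Section
\ref{soliton-sec}, and first claim that
\begin{equation}\label{omega-bound}
c\le\omega\le1-c\qquad\mbox{for all }v\mbox{ and }t .
\end{equation}
Normalization does not change $\omega$, so we may work at time $-1$.
The area measure is at most $C|x'|^{-b}$ and so does not charge
$\{x'=0\}$. Hence $X_1\to0$ as $\rho_1\to0$. For small $\rho_1$ on the
unit sphere, the relation $S(h)\approx\rho_1^{-b}$ reads
$(X_1/\rho_1)^{m-1}dX_1/d\rho_1\approx\rho_1^{-b}$. Thus
\begin{equation}\label{tip}
X_1^m\approx\rho_1^{m-b},
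\end{equation}
and (\ref{radial-S}) gives (\ref{omega-bound}) there. Elsewhere it
follows from Lemma \ref{interior}.

With $s$ as in Lemma \ref{connection}, the orbits of (\ref{ode})
foliate the open square. Label them by their values at $p=\frac12$. Let
$\bar\omega$ be the orbit whose label is the supremum of the labels met
by the graphs of $\omega(\cdot,t)$, $t<0$. Suppose
$\bar\omega>\omega_*$. By (\ref{omega-bound}) and Lemma
\ref{connection}, the supremum is approached at points with bounded
$v$. In particular it is less than $1$.

Normalize at the corresponding times and pass to a smooth limit. We get
a solution $\omega\le\bar\omega$ of (\ref{omega-eq}) which touches
$\bar\omega$ at an interior point. Since $\bar\omega$ annihilates the
local operator in (\ref{omega-eq}), the difference satisfies a linear
parabolic equation. By the strong maximum principle,
$\omega=\bar\omega$ at that time. This contradicts (\ref{omega-bound}).
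So $\omega\le\omega_*$, and in the same way $\omega\ge\omega_*$.

The blow-down is therefore
$\diag(\lambda_1(t)I_m,\lambda_2(t)I_k)\Sigma$. Put
$T=(\lambda_1^{2m-b}\lambda_2^{2k})^{1/q}$. Equation (\ref{radial-eq})
gives $\lambda_i'/\lambda_i=-\beta_i/T$, so $T'=-1$ by
(\ref{exponents}). Since $z\approx1/|t|$, we have $T=|t|$.
\end{proof}

\begin{cor}\label{slow}
Suppose $m\le n$. After a permutation of coordinates, define a positive
diagonal $A(t)\in\G$ and $T(t)>0$ by requiring that $A(t)\K_t$ and
$\Sigma_{-T(t)}$ have the same widths in the directions
$e_1,e_{m+1},\dots,e_{n+1}$. Then as $t\to-\infty$,
$$T(t)/|t|\to1,\qquad\dist(\Sigma_t,A(t)\K_t)\to0,\qquad
A(2t)A(t)^{-1}\to I .$$
\end{cor}

\begin{proof}
By Proposition \ref{liouville}, when $|t|$ and $r_{(m+1)}/r_{(1)}$ are
both large, passing from $t$ to $2t$ multiplies this ratio by nearly
$2^{\beta_2-\beta_1}>1$. So the ratio tends to infinity as
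$t\to-\infty$, and the set of the $m$ thinnest directions is eventually
constant. Proposition \ref{liouville} now applies along every sequence
of times tending to $-\infty$.
\end{proof}

\section{The linearized flow}\label{linear-sec}

From here until the proof of Theorem \ref{classify}, no reflection
symmetry is assumed. On the soliton, put
$$y_i=\frac{\rho_iX_i}{|t|\psi},\qquad y=y_2,\qquad\tau=-\log|t| .$$
Then $\beta_1y_1+\beta_2y_2=1$, and $y\in(0,1/\beta_2)$ is a
self-similar coordinate on the profile curve. The singular subspace
$\{x'=0\}$ is the end $y_1=0$. We impose there the condition
\begin{equation}\label{flux}
\lim_{\delta\to0}\iint_{y_1>\delta}
S(h)\,h^{ij}(\xi f_{ij}-f\xi_{ij})=0
\end{equation}
for all $\xi$ smooth on $\sph^n$ and compactly supported in time. An
\emph{infinitesimal symmetry} is the derivative of the support function
of $\Sigma_t$ along a curve of symmetries through the identity.

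\begin{pro}\label{gap}
Let $f$ be a bounded solution of $\LL f=0$ along $\Sigma_t$ on
$\{x'\ne0\}$, for $t$ in a neighborhood of $[-1,t_1]$. Assume
(\ref{flux}), and that $|f|\le h$ at $t=-1$. Then there is an
infinitesimal symmetry $f_0$, of size at most $C$, such that
$$|f-f_0|\le C_\varepsilon|t|^\eta h$$
whenever $-\frac12\le t\le t_1$ and $\hat x=R_{|t|}x$ satisfies
$|\hat x'|\ge\varepsilon|\hat x|$. The constants $C$, $C_\varepsilon$
and $\eta>0$ do not depend on $f$ or $t_1$.
\end{pro}

\begin{proof}
\emph{Step 1: separation of variables.} We have
\begin{gather*}
|t|\Box=\partial_\tau-\A-\frac\alpha{y_1}\Delta_{\sph^{m-1}}
-\frac\alpha{y_2}\Delta_{\sph^{k-1}},\\
\A=a(y)\,\partial_y^2+(y_0-y)\,\partial_y,\qquad y_0=2k\alpha .
\end{gather*}
The drift is read off from $\Box(|t|y)=-2k\alpha$, which is
(\ref{jacobi}). The formulas of Section \ref{soliton-sec}, at $t=-1$,
give $a=\alpha\beta_1^2y_1y_2/(z\omega(1-\omega))\approx y_1y_2$ and
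$|y_v|\approx y_1y_2$. By (\ref{exponents}), $0<y_0<1/\beta_2$.

Choose $\varpi>0$ with $(a\varpi)'=(y_0-y)\varpi$, so that
$\A\varphi=\varpi^{-1}(a\varpi\varphi')'$. At each end $a\varpi$ tends
to zero at a power rate, and it is comparable to the integral of
$\varpi$ up to that end. Moreover $\varpi\,dy$ is comparable to the
image of the measure $\psi S(h)$ at $t=-1$. Indeed, the cofactor matrix
is divergence free, so the spatial part of $\Box$ is symmetric for
$\psi S(h)$. The change to self-similar variables only adds a drift of
size $O(a)$.

Expand $f/\psi$ in products of spherical harmonics of degrees
$(l_1,l_2)$. On $\sph^0$ the degrees are $0$ and $1$. A coefficient
$\varphi(y,\tau)$ satisfies
$$\varphi_\tau=(\A-W)\varphi,\qquad
W=\frac{\alpha\,l_1(l_1+m-2)}{y_1}+\frac{\alpha\,l_2(l_2+k-2)}{y_2}.$$
Let $U_i=\rho_i/\psi$ at $t=-1$. Translations and (\ref{jacobi}) provide
the following eigenfunctions of $W-\A$:
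$$\begin{array}{c|ccccc}
(l_1,l_2)&(0,0)&(1,0)&(0,1)&(0,2)&(1,1)\\ \hline
\mbox{function}&1,\ y-y_0&U_1&U_2&y&U_1X_2\\
\mbox{eigenvalue}&0,\ 1&1-\beta_1&1-\beta_2&1&1+\beta_2-\beta_1
\end{array}$$
The first four columns give infinitesimal symmetries: translations in
time and space, and the symmetric elements of the Lie algebra of $\G$.
By (\ref{tip}), $U_1\approx y_1^{m/(2m-b)}$, where the exponent lies in
$(\frac12,1)$. Also $U_2\approx y_2^{1/2}$.

\emph{Step 2: the ends.} Mollify $\varphi$ in $\tau$, so that $\varphi$
and $(\A-W)\varphi$ are bounded. We claim that near the end $y_i=0$,
\begin{equation}\label{ends}
|\varphi'|\le C\ \mbox{ if }l_i=0,\qquad
|\varphi|+y_i|\varphi'|\le CU_i\ \mbox{ if }l_i\ge1,
\end{equation}
where $C$ may depend on $\varphi$. For $i=2$ this follows from
smoothness.

Let $i=1$ and $l_1\le1$. Near $\{x'=0\}$, take $\xi$ in (\ref{flux}) to
be a function of time, times a spherical harmonic in $x''/|x''|$, times
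$|x''|$ if $l_1=0$ or a coordinate of $x'$ if $l_1=1$. Green's formula
gives
$$a\varpi\,(U\varphi'-\varphi U')\to0\qquad\mbox{as }y_1\to0,$$
where $U=U_2$ or $U=U_1$ respectively. The derivative of this
expression is $O(\varpi U)$. Integrating, we find
$|(\varphi/U)'|\le C/U$. Since $1/U$ is integrable at this end, and
$U_2'$ and $y_1U_1'/U_1$ are bounded there, (\ref{ends}) follows.

If $l_1\ge2$, then near the end $(W-\A)U_1\ge cU_1/y_1\to\infty$, and
$y_1^{-\delta}$ is an unbounded supersolution for small $\delta$. The
maximum principle gives $|\varphi|\le CU_1$. The equation, on dyadic
intervals in $y_1$, then bounds $y_1\varphi'$.

\emph{Step 3: the spectral gap.} On functions satisfying (\ref{ends}),
let $\E(\varphi)=\int(a\varphi'^2+W\varphi^2)\varpi\,dy$, and let
$\|\cdot\|$ be the norm of $L^2(\varpi)$. Since $U_i^2\le Cy_i$, these
are finite, and there are no boundary terms in Green's formula. For the
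same reason, each positive function $V$ used below satisfies
\begin{equation}\label{ground}
\E(\varphi)=\int\left(\frac{(W-\A)V}V\,\varphi^2
+aV^2\big((\varphi/V)'\big)^2\right)\varpi\,dy .
\end{equation}

If $l_1\ge2$, take $V=y_1$; then $(W-\A)V\ge V+\alpha b$. If $l_2\ge3$,
take $V=y$; then $(W-\A)V\ge V+\alpha$. If $l_1,l_2\ge1$, take
$V=U_1X_2$. In all these cases
\begin{equation}\label{poincare}
\E(\varphi)\ge(1+\eta)\|\varphi\|^2
\end{equation}
for a fixed $\eta>0$. Here we have used $b>0$ and $\beta_2>\beta_1$.

Only the first four columns of the table remain. For
$V=C-y_1^{1-\delta}-y_2^{1-\delta}$ with $\delta$ small, $-\A V/V$ tends
to infinity at both ends. So by (\ref{ground}) the closure of $\E$ has
discrete spectrum. Suppose $\varphi\ne0$ is a combination of
eigenfunctions with eigenvalues at most $1$, and $\varphi(y_0)=0$. Use
(\ref{ground}) with $V=|y-y_0|$ on each side of $y_0$; it passes to the
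closure as a lower bound for $\E$. We find that $W=0$ and that
$\varphi$ is a multiple of $y-y_0$.

This is possible only for $(l_1,l_2)=(0,0)$. The other cases with $W=0$
are $m=l_1=1$ and $k=l_2=1$. There $1/(a\varpi)$ is integrable at the
corresponding end, so every function in the form domain vanishes at
that end. Counting dimensions, we see that the table lists all
eigenvalues which are at most $1$. After decreasing $\eta$,
(\ref{poincare}) holds on the orthogonal complement of these
eigenfunctions.

Let $f_0/\psi$ be the projection of $f/\psi$ onto them. By Green's
formula it is an infinitesimal symmetry, and its size is controlled at
$t=-1$. Each coefficient of the remainder satisfies
$\frac d{d\tau}\|\varphi\|^2=-2\E(\varphi)$. Remove the mollification
and sum over the harmonics. The $L^2$ norm of $(f-f_0)/\psi$ is then at
most $C|t|^{1+\eta}$. Since $\psi\approx h/|t|$, interior parabolic
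estimates finish the proof.
\end{proof}

\section{Stability of the solitons}\label{stab-sec}

\begin{pro}\label{improve}
There are constants $\delta_1,C>0$ and a power $L$ of $2$ with the
following property. Let $\K$ be either $\Sigma_t$, or a smooth flow with
weight $w_E$, $|E|\le\delta_1$, such that
$\dist(\Sigma_t,\K_t)\le\delta_1$ on $[-2L,-\frac14]$. Let $\tK$ be a
smooth flow with weight $w_{\tilde E}$, $[\tilde E]\le\delta_1$, and
suppose
$$\nu=\dist(\K_{-L},\tK_{-L})+\|w-\tilde w\|_*/\delta_1\le\delta_1 .$$
Then there is a symmetry with $|A-I|+|\tau|+|X|\le C\nu$ such that
$$\dist\big(\K_{-1},\,A(\tK_{-1+\tau}+X)\big)\le\nu/4 .$$
\end{pro}

\begin{proof}
Fix a large $L$, and consider a sequence of such pairs with
$\delta_1\to0$ and $\nu>0$. It suffices to prove the conclusion along a
subsequence, with $C$ depending only on $L$.

By (\ref{growth}), $u=(\tilde h-h)/\nu$ is bounded on $[-L,-\frac12]$.
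On $[-L,-L/4]$ we have $|u|\le Ch$ with $C$ independent of $L$. Both
flows converge to $\Sigma_t$, smoothly on
$\{x'\ne0\}\times(-L,-\frac12)$. There $u$ solves a linear parabolic
equation whose right side tends to zero. So a subsequence converges to
a bounded solution $f$ of $\LL f=0$.

We check (\ref{flux}). The symmetry of mixed volumes \cite{schneider}
gives, at each time,
\begin{equation}\label{mixed}
\frac1\nu\int\xi\,(\tilde w\tilde\psi^{-q}-w\psi^{-q})
=\int u\;\sum_{i=0}^{n-1}dS\big(\xi,\K_t[i],\tK_t[n-1-i]\big),
\end{equation}
with mixed area measures on the right. Integrate in time. Over
$\{y_1>\delta\}$ the two sides converge to $\iint\xi Sh^{ij}f_{ij}$ and
$\iint fSh^{ij}\xi_{ij}$. We must show that $\{y_1\le\delta\}$
contributes little when $\delta$ is small.

On the right, the total variation of the measure is at most a constant
times the area measure of $\K_t+\tK_t+B_1$, where $B_1$ is the unit
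ball. This converges weakly to the area measure of $2\Sigma_t+B_1$,
which does not charge $\{x'=0\}$.

On the left, $\int|\tilde w-w|\le C\|w-\tilde w\|_*=o(\nu)$. Also
$(\tilde\psi^{-q}-\psi^{-q})/\nu=\Psi\,\partial_tu$, where $\Psi$ is
bounded and has bounded variation in $t$. For fixed $x$, the condition
$y_1\le\delta$ defines an interval of times. Integrating by parts in
$t$, we bound the contribution by $C\int|x'|^{-b}$ over a small
neighborhood of $\{x'=0\}$. This proves (\ref{flux}).

Apply Proposition \ref{gap} at scale $L/2$ to obtain $f_0$. Act on
$\tK$ by a symmetry generated by $-\nu f_0$. By (\ref{weight-est}), the
weights still differ by $o(\nu)$. The new function $u$ converges to
$f-f_0$ away from $\{x'=0\}$. It satisfies $|u|\le Ch$ at time $-L/4$,
because at that scale $\tilde h$ is uniformly Lipschitz in space and
time.

Let $N_i$ be the upper limit, along the sequence, of $\max|u|/h$ at
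time $-2^{-i}L$. Then (\ref{no-conc}), at the successive dyadic scales,
gives
$$N_2\le C,\qquad N_{i+1}\le\tfrac14N_i+C2^{-\eta i},$$
with constants independent of $L$. If $L$ is large, the value at time
$-1$ is less than $\frac14$.
\end{proof}

We now iterate. Let $\tK$ be a smooth flow with weight $w_E$, and put
$$e_i=[E]\,L^{-\kappa(\beta_2-\beta_1)i}.$$
Let $\K$ be either $\Sigma_t$, or an ancient smooth flow with weight
$w_E$ such that $\dist(\Sigma_t,\K_t)\to0$ as $t\to-\infty$. Suppose
$N_J=\dist(\K_{-L^J},\tK_{-L^J})$ is small. Apply Proposition
\ref{improve} at the scales $L^i$, $i=J-1,J-2,\dots$, and compose the
symmetries. We obtain flows $A_i(\tK_{t+\tau_i}+X_i)$, with $A_J=I$,
whose distances $N_i$ from $\K_t$ at $t=-L^i$ satisfy
\begin{gather}
N_i\le\nu_i/4,\qquad\nu_i\le N_{i+1}+C\sigma_i,\label{iter}\\
|A_i-A_{i+1}|+L^{-i}|\tau_i-\tau_{i+1}|+|R_{L^i}^{-1}(X_i-X_{i+1})|
\le C\nu_i .\label{increments}
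\end{gather}
By (\ref{weight-est}), we may take $\sigma_i=e_i$ in the first case and
$\sigma_i=|A_{i+1}-I|\,e_i$ in the second.

Summing (\ref{iter}) gives $\sum_{i\ge i_0}\nu_i\le C(N_J+e_{i_0})$. So
$A_i$ stays near $I$, and the iteration continues down to any $i_0$ for
which $e_{i_0}$ is small and $\K$ is close to $\Sigma_t$ for
$t\le-L^{i_0}/4$. By (\ref{growth}), the $i$th flow stays within
$C(N_i+e_i)$ of $\K_t$ on $[-L^i,-L^{i-2}]$.

\section{Proofs of Theorems}\label{final-sec}

\begin{proof}[Proof of Theorem \ref{exist-unique}]
We have $\Sigma^B_t=A\Sigma_t$ with $A\in\G$. Apply $A^{-1}$. We must
then show, for each invertible $E$, that exactly one ancient smooth
flow with weight $w_E$ shrinks to the origin at time $0$ and satisfies
$\dist(\Sigma_t,\K_t)\to0$ as $t\to-\infty$.

For existence, fix a large $i_0$. For each large $J$, start a smooth
flow $\tK$ with weight $w_E$ within distance $e_J$ of $\Sigma_{-L^J}$,
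and iterate against $\Sigma_t$. By (\ref{iter}) and (\ref{increments}),
$\nu_i+|A_i-I|\le Ce_i$. Translate $\tK$ in space and time so that
$\tau_{i_0}=0$ and $X_{i_0}=0$. Summing (\ref{increments}) from $i_0$,
we see that $L^{-i}\tau_i$ and $R_{L^i}^{-1}X_i$ tend to zero as
$i\to\infty$, uniformly in $J>i$. Hence for some $t_1<0$,
$$\dist(\Sigma_t,\tK_t)\le\epsilon(t)\qquad\mbox{for }-L^{J-1}\le t\le t_1,$$
where $t_1$ and $\epsilon$ are independent of $J$, and
$\epsilon(t)\to0$ as $t\to-\infty$.

For very negative $t$, the Harnack inequality bounds the speed from
both sides. Lemma \ref{interior}, with $n+1$ in place of $m$, then gives
estimates on all of $\sph^n$. A subsequence converges as $J\to\infty$
to an ancient smooth flow. Continue it until it shrinks to a point, and
translate this point to the origin of space-time. The asymptotic
behavior is unchanged.

For uniqueness, let $\K$ and $\tK$ be two such flows, and iterate $\tK$
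against $\K$. Here $N_J\to0$ as $J\to\infty$. Put
$\bar\nu=\sum_{i_0\le i<J}\nu_i$. Since $\sigma_i\le C\bar\nu e_i$,
summing (\ref{iter}) gives
$$\bar\nu\le N_J+\tfrac14\bar\nu+Ce_{i_0}\bar\nu .$$
So $\bar\nu\le2N_J$ if $i_0$ is large. Let $J\to\infty$. Then
$A_{i_0}\to I$ and $N_{i_0}\to0$. Volume is strictly monotone in time,
so $\tau_{i_0}$ converges, and $\K_{-L^{i_0}}$ is a translate of a time
slice of $\tK$. Both flows shrink to the origin at time $0$, so they
agree for $t\ge-L^{i_0}$. This holds for all large $i_0$.

Finally, $\K^B$ is entire because $\beta_1>0$. An orthogonal map which
commutes with $B$ preserves $\Sigma^B_t$, and so it preserves $\K^B$ by
uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
Each $\K^B$ is entire and unconditional. For $B\ne0$, its support
function grows like $|t|^{\beta_1}$ on $\ker B$, and
$|t|^{-\beta_2}h(x,t)$ tends to a fixed multiple of $|Bx|$. So
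$B\mapsto\K^B$ is injective. The last assertion of the theorem is part
of Proposition \ref{speed}, since $\alpha<1/(n+1)$ means $b<1$.

Let $\K$ be an entire unconditional ancient oval, and define $m$ as in
Section \ref{blow-sec}. If $m=n+1$, then $\K=\K^0$ by Lemma
\ref{symmetry}. Otherwise $1\le k<q-1$, and it remains to show that the
matrices $A(t)$ of Corollary \ref{slow} converge.

By that corollary, $|A(t)|+|A(t)^{-1}|=|t|^{o(1)}$. Iterate
$\tK=A(-L^J)\K$ against $\Sigma_t$. We have $N_J\to0$ and
$[E]=L^{o(J)}$. So for large $J$ there is a fixed $\theta<1$ with
$e_i\le\theta^J$ for $i\ge J/4$, and the iteration continues that far.
After increasing $\theta$, (\ref{iter}) gives
$$\nu_i\le4^{i+1-J}+Ce_i\le C\theta^J\qquad\mbox{for }J/4\le i\le3J/4 .$$
In this range the matrices $A_i$ differ from each other by
$O(J\theta^J)$, and from $I$ by $o(1)$.

Consequently, for these $i$ and for $t\in[-L^i,-L^{i-2}]$, the
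coordinate widths of $\K_{t+\tau_i}$ equal $|t|^{\beta_1}$ or
$|t|^{\beta_2}$ times constants independent of $i$ and $t$, up to a
factor $1+O(J\theta^J)$. So $\log A(\cdot)$ oscillates by
$O(J\theta^J)$ on the set of these times $t+\tau_i$. Also
$T(t+\tau_i)=(1+o(1))|t|$, and hence $t+\tau_i=(1+o(1))t$ by Corollary
\ref{slow}. These times therefore cover $[-L^{2J/3},-L^{J/3}]$.

Consecutive intervals of this form overlap, and
$\sum J\theta^J<\infty$. Thus $A(t)$ converges to a diagonal
$A\in\G$, and $\dist(A^{-1}\Sigma_t,\K_t)\to0$. We have
$A^{-1}\Sigma_t=\Sigma^B_t$ for a positive semidefinite $B$ of rank $k$.
By Theorem \ref{exist-unique}, $\K=\K^B$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{andrews94} B.~Andrews. Harnack inequalities for evolving
hypersurfaces. \emph{Math. Z.}, 217:179--197, 1994.

\bibitem{andrews96} B.~Andrews. Contraction of convex hypersurfaces by
their affine normal. \emph{J. Differential Geom.}, 43:207--230, 1996.

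\bibitem{agn} B.~Andrews, P.~Guan, and L.~Ni. Flow by powers of the
Gauss curvature. \emph{Adv. Math.}, 299:174--201, 2016.

\bibitem{ads} S.~Angenent, P.~Daskalopoulos, and N.~\v Se\v sum.
Uniqueness of two-convex closed ancient solutions to the mean curvature
flow. \emph{Ann. of Math.}, 192:353--436, 2020.

\bibitem{bcnsww} T.~Bourni, J.~Clutterbuck, X.~H. Nguyen, A.~Stancu,
G.~Wei, and V.-M. Wheeler. Ancient solutions for flow by powers of the
curvature in $\R^2$. arXiv:2005.07642.

\bibitem{bcd} S.~Brendle, K.~Choi, and P.~Daskalopoulos. Asymptotic
behavior of flows by powers of the Gaussian curvature.
\emph{Acta Math.}, 219:1--16, 2017.

\bibitem{caf} L.~A. Caffarelli. A localization property of viscosity
solutions to the Monge-Amp\`ere equation and their strict convexity.
\emph{Ann. of Math.}, 131:129--134, 1990.

\bibitem{ccd} B.~Choi, K.~Choi, and P.~Daskalopoulos. Uniqueness of
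ancient solutions to Gauss curvature flow asymptotic to a cylinder.
arXiv:2004.11754.

\bibitem{ccn} B.~Choi, K.~Choi, and D.~Noh. Ancient Gauss curvature
flows of bounded width. arXiv:2510.05614.

\bibitem{cdz} B.~Choi, W.~Du, and Z.~Zhao. Classification of ancient
ovals in higher dimensional mean curvature flow. arXiv:2601.09441.

\bibitem{chow85} B.~Chow. Deforming convex hypersurfaces by the $n$th
root of the Gaussian curvature. \emph{J. Differential Geom.},
22:117--138, 1985.

\bibitem{chow91} B.~Chow. On Harnack's inequality and entropy for the
Gaussian curvature flow. \emph{Comm. Pure Appl. Math.}, 44:469--483,
1991.

\bibitem{dhs} P.~Daskalopoulos, R.~Hamilton, and N.~\v Se\v sum.
Classification of compact ancient solutions to the curve shortening
flow. \emph{J. Differential Geom.}, 84:455--464, 2010.

\bibitem{dh} W.~Du and R.~Haslhofer. On uniqueness and nonuniqueness of
ancient ovals. arXiv:2105.13830.

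\bibitem{gh} C.~E. Guti\'errez and Q.~Huang. A generalization of a
theorem by Calabi to the parabolic Monge-Amp\`ere equation.
\emph{Indiana Univ. Math. J.}, 47:1459--1480, 1998.

\bibitem{hm} M.~Hairer and J.~C. Mattingly. Yet another look at Harris'
ergodic theorem for Markov chains. \emph{Progr. Probab.}, 63:109--117,
2011.

\bibitem{krylov} N.~V. Krylov. \emph{Nonlinear Elliptic and Parabolic
Equations of the Second Order}. Reidel, 1987.

\bibitem{lt} J.~Loftin and M.-P. Tsui. Ancient solutions of the affine
normal flow. arXiv:math/0602484.

\bibitem{rs} S.~Risa and C.~Sinestrari. Ancient solutions of geometric
flows with curvature pinching. arXiv:1710.00361.

\bibitem{schneider} R.~Schneider. \emph{Convex Bodies: The
Brunn-Minkowski Theory}. Second edition, Cambridge University Press,
2014.

\bibitem{wz} X.-J. Wang and R.~Zhu. Compact convex ancient solutions to
the Gauss curvature flow. arXiv:2612.41264.

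\end{thebibliography}

\end{document}
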